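\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notations}[theorem]{Notations}
\newtheorem{example}[theorem]{Example}
\newtheorem{note}[theorem]{Note}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\OS}{\Omega^\infty_{\PP^1}\Sigma^\infty_{\PP^1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}

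\begin{document}

\title[A motivic Kuiper--Henderson theorem]{A motivic Kuiper--Henderson theorem for smooth schemes and open pairs over an infinite perfect field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The theorems of G.~Garkusha, I.~Panin and A.~Tsybyshev provide geometric models for motivic infinite loop spaces. Such models are determined only up to weak equivalence. We show that in infinite dimension the weak equivalences themselves become geometric, as they do for Hilbert manifolds.

Over an infinite perfect field we single out a class of smooth affine ind-varieties, called Oka ind-varieties, and prove that the space of isomorphisms between two of them is equivalent to the space of their motivic equivalences. Each $\A^1$-connected smooth scheme is equivalent to exactly one Oka ind-variety, up to isomorphism. The same holds for $X/U$ whenever $U$ is dense and open in a smooth scheme $X$, and, in characteristic different from $2$, for $\OS(X/U)$. In particular, two smooth projective rational varieties are $\A^1$-weakly equivalent if and only if a single ind-variety is an $\A^\infty$-bundle over both of them.
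\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Voevodsky introduced framed correspondences in~\cite{VoNotes} in order to replace the abstract fibrant replacements of motivic homotopy theory with objects of algebraic geometry. Garkusha and Panin~\cite{GP} achieved this for the spaces $\OS(X_+)$, and Tsybyshev~\cite{Ts} for the spaces $\OS(X/U)$ attached to open pairs. In~\cite{EHKSY} the former spaces are represented, up to group completion, by smooth ind-schemes.

These results make the spaces geometric, but not the equivalences between them. The geometric meaning of an $\A^1$-weak equivalence is unclear even for smooth projective varieties. The basic examples are the projections of affine space bundles. Others come from the $\A^1$-$h$-cobordisms of Asok and Morel~\cite{AM}, who classified rational surfaces up to $\A^1$-weak equivalence.

In topology the gap between homotopy equivalence and isomorphism closes in infinite dimension. Homotopy equivalent Hilbert manifolds are isomorphic, by the work of Burghelea--Kuiper, Eells--Elworthy and Henderson~\cite{BK,EE,Hen}. The same is true for manifolds modelled on $\colim\mathbb R^n$, see~\cite{Sak}. We prove the algebraic counterpart, Theorem~\ref{main}. It identifies the $\A^1$-connected motivic spaces which are colimits of sequences of smooth schemes with the isomorphism classes of certain ind-varieties. It also identifies their spaces of self-equivalences with the singular complexes of automorphism groups. For smooth projective rational varieties of any dimension it follows that affine space bundles account for all $\A^1$-weak equivalences, once the fibre $\A^\infty$ is allowed.

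Several older ideas enter the proof. Sprays are due to Gromov~\cite{Gr}; for their algebraic theory and their existence on rational varieties see~\cite{For,AKZ,Ban}. Our local arguments adapt the patching methods of Quillen, Suslin and Lindel~\cite{Qu,Sus,Lin}. We pass from naive to motivic homotopy through the criterion of Asok, Hoyois and Wendt~\cite{AHW}, who applied it to homogeneous spaces. Isomorphisms are built by going back and forth, as in~\cite{Sak}.

\section{The main theorem and its reduction to four groups of statements}

The field $k$ is infinite and perfect. Smooth schemes are separated and of finite type over $k$, and a \emph{variety} is an irreducible smooth scheme.

\begin{notations}
$H(k)$ is the $\infty$-category of motivic spaces of~\cite{MV}, and $\Map$ denotes its mapping spaces. Smooth schemes and the quotients $X/U$ are compact objects of $H(k)$. The algebraic simplex $\{t_0+\dots+t_n=1\}$ is $\Delta^n$, while the simplicial one is $\Delta[n]$. A \emph{homotopy} is a morphism $Z\times\A^1\to M$. Two morphisms are \emph{homotopic} if a finite chain of homotopies joins them.

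A \emph{smooth affine ind-scheme} is a presheaf $M=\colim M_n$ on affine $k$-schemes, where $M_1\subset M_2\subset\cdots$ are closed immersions of smooth affine schemes. An example is $\A^\infty=\colim\A^n$. Morphisms are morphisms of presheaves. A morphism from an affine scheme to $M$ is a closed immersion, or is finite, if it is so as a morphism to some $M_n$.

We put $\Hom_\bullet(N,M)=\Hom(N\times\Delta^\bullet,M)$. Its $n$-simplices are also viewed as morphisms $N\times\Delta^n\to M\times\Delta^n$ over $\Delta^n$. The invertible ones form a simplicial subset $\Iso_\bullet(N,M)$.
\end{notations}

\begin{definition}
A variety $X$ is \emph{parametrized} if some morphism $\A^N\to X$ has a section over a dense open subset of $X$.
\end{definition}

\begin{example}\label{ex}
A variety containing an affine space as an open subset is parametrized. So is every proper retract rational variety, in particular every projective rational variety. So are the complement of a closed subset of codimension at least $2$ in $\A^N$, and any vector bundle torsor over a parametrized variety. The proofs are in the Appendix.
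\end{example}

\begin{definition}\label{d:oka}
An \emph{Oka ind-variety} is a smooth affine ind-scheme with a presentation $M=\colim M_n$ such that
\begin{enumerate}
\item each $M_n$ is a parametrized variety;
\item each inclusion $M_n\times 0\to M$ extends to a closed immersion $M_n\times\A^1\to M$.
\end{enumerate}
\end{definition}

For instance, $X\times\A^\infty$ is an Oka ind-variety for every parametrized affine variety $X$.

\begin{definition}
A motivic space is \emph{ind-smooth} if it is the colimit of a sequence in $H(k)$ whose terms are smooth schemes.
\end{definition}

\begin{theorem}\label{main}
The following holds.
\begin{enumerate}
\item Let $M$ and $M'$ be Oka ind-varieties. The canonical map
\[\Iso_\bullet(M,M')\longrightarrow\Map(M,M')\]
is a weak equivalence onto the subspace of equivalences. In particular, every equivalence $M\simeq M'$ in $H(k)$ is induced by an isomorphism of ind-schemes.
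\item A motivic space $\cX$ is equivalent to an Oka ind-variety if and only if it is $\A^1$-connected and ind-smooth. This ind-variety $M(\cX)$ is unique up to isomorphism.
\item Let $U$ be a dense open subscheme of a nonempty smooth scheme $X$. Then $X/U$ satisfies the conditions of $(2)$. If $\operatorname{char}k\neq2$, then so does $\OS(X/U)$.
\end{enumerate}
\end{theorem}

By an \emph{$\A^\infty$-bundle} over $X$ we mean an ind-scheme over $X$ which is isomorphic to $X\times\A^\infty$ Zariski-locally on $X$.

\begin{corollary}\label{c:bundle}
Let $X$ and $Y$ be parametrized varieties, for example smooth projective rational varieties. They are $\A^1$-weakly equivalent if and only if there is an ind-scheme which is an $\A^\infty$-bundle over both. If $X$ and $Y$ are affine, this happens if and only if $X\times\A^\infty\cong Y\times\A^\infty$.
\end{corollary}

The first assertion of the next corollary is an algebraic form of Bessaga's theorem~\cite{Bes} on the unit sphere of a Hilbert space.

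\begin{corollary}\label{c:sphere}
The infinite quadric $\colim_n\{x_1y_1+\dots+x_ny_n=1\}$ is isomorphic to $\A^\infty$. An affine variety $X$ satisfies $X\times\A^\infty\cong\A^\infty$ if and only if it is a retract of some $\A^n$. The simplicial group $\Iso_\bullet(\A^\infty,\A^\infty)$ is contractible.
\end{corollary}

\begin{corollary}\label{c:stable}
Let $X$ and $Y$ be any nonempty smooth schemes, and let $T=\A^1/\mathbb G_m$. Then $\Sigma^\infty X_+\simeq\Sigma^\infty Y_+$ in $SH(k)$ if and only if $M(T^{\wedge n}\wedge X_+)\cong M(T^{\wedge n}\wedge Y_+)$ for some $n\geq1$.
\end{corollary}

\begin{note}
Infinite dimension is essential in the last assertion of Corollary~\ref{c:bundle}. The quadric $xy=z(1-z)$ and a nontrivial line bundle over it are equivalent parametrized varieties, but the canonical class distinguishes their products with all finite-dimensional affine spaces.

Ind-smoothness is a real restriction. Every map from a smooth scheme $Y$ to the simplicial circle is trivial, because $H^1_{Nis}(Y,\mathbb Z)=0$, so the circle is not ind-smooth. We obtain no unstable classification of varieties which are not $\A^1$-connected.
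\end{note}

The statements used in the proof fall into four groups:
\begin{enumerate}
\item results quoted from the literature;
\item extension of homotopies with values in a parametrized variety;
\item the structure of the mapping spaces of Oka ind-varieties;
\item smooth models for open pairs and for their framed correspondences.
\end{enumerate}

\subsection{Group 1}

Every smooth scheme carries a vector bundle torsor with affine total space, by Jouanolou and Thomason~\cite[Proposition 4.4]{Wei}. We also use the following three results.

\begin{theorem}[{\cite[Proposition 2.1.3]{AHW}}]\label{t:AHW}
Let $F$ be a presheaf on smooth schemes, and put $S(A)=F(\Spec A\times\Delta^\bullet)$. Suppose that $S(A)$ is the homotopy pullback of $S(A_g)\to S(B_g)\leftarrow S(B)$ for every \'etale map $A\to B$ of smooth $k$-algebras and every $g\in A$ with $A/g\cong B/g$. Then $S(A)\to\Map(\Spec A,F)$ is a weak equivalence for all smooth $k$-algebras $A$.
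\end{theorem}

\begin{lemma}[Gabber, see {\cite[Theorem 3.1.1]{CHK}}]\label{l:Gabber}
Let $B$ be an affine variety, $h\neq0$ a function on it, and $b\in V(h)$. There exist
\begin{itemize}
\item a local ring $R$ of an affine space,
\item a polynomial $g\in R[y]$ which is nonzero modulo the maximal ideal of $R$,
\item a semilocal ring $\cO$ of $B$ at a finite set of points containing $b$,
\end{itemize}
and a flat map $R[y]\to\cO$ such that $R[y]/g\cong\cO/g$ and $\cO_g=\cO_h$.
\end{lemma}

To obtain this form from the cited one, localize the base of the presentation at the image of $b$. Then let $g$ be an equation for the image of $V(h)_{red}$, and take all points of $V(h)$ over the closed point of the base.

\begin{theorem}[\cite{Ts}]\label{t:Ts}
Let $\operatorname{char}k\neq2$, and let $U$ be dense and open in a smooth scheme $X$. Then $C_*Fr(-,(X,U))$ is Nisnevich-locally connected and Nisnevich-locally equivalent to $\OS(X/U)$.
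\end{theorem}

\subsection{Group 2}

\begin{definition}
Let $A$ be a $k$-algebra. A point $x\in X(A)$ is \emph{inessential} if $x=P(\xi)$ for some $k$-morphism $P\colon\A^N\to X$ and some $\xi\in A^N$.
\end{definition}

Homomorphisms of $k$-algebras preserve inessential points. A point which becomes inessential in a localization of $A$ does so after inverting a single element.

\begin{proposition}\label{p:local}
Let $X$ be a parametrized affine variety, and let $\cO$ be a local ring of a smooth scheme. Then all points of $X(\cO[t])$ are inessential, and hence so are all points of $X(\cO)$.
\end{proposition}

\begin{proposition}\label{p:HEP}
Let $X$ be a parametrized affine variety, and let $Z\subset U$ be a closed immersion of smooth affine schemes. For each $f\colon U\to X$, every homotopy starting at $f|_Z$ extends to a homotopy starting at $f$.
\end{proposition}

\subsection{Group 3}

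In this group $M$ and $M'$ are Oka ind-varieties.

\begin{proposition}\label{p:fib}
For a closed immersion $Z\subset U$ of smooth affine schemes, the restriction $\Hom_\bullet(U,M)\to\Hom_\bullet(Z,M)$ is a Kan fibration.
\end{proposition}

\begin{proposition}\label{p:naive}
For a smooth affine scheme $U$, the map $\Hom_\bullet(U,M)\to\Map(U,M)$ is a weak equivalence.
\end{proposition}

\begin{theorem}\label{t:compress}
Let $F$ be an $n$-simplex of $\Hom_\bullet(M,M')$, where $n\geq0$. Suppose that its vertices are motivic equivalences and that its boundary lies in $\Iso_\bullet(M,M')$. Then $F$ is simplicially homotopic, relative to its boundary, to a simplex of $\Iso_\bullet(M,M')$.
\end{theorem}

\subsection{Group 4}

\begin{proposition}\label{p:model}
Let $Y$ be a nonempty smooth affine scheme, and let $f\in\cO(Y)$ be a nonzerodivisor. Then $Y/Y_f$ is equivalent in $H(k)$ to a parametrized affine variety.
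\end{proposition}

\begin{proposition}\label{p:Fr}
Let $U$ be an open subscheme of a smooth affine scheme $X$. Then the motivic space defined by $Fr(-,(X,U))$ is ind-smooth.
\end{proposition}

\subsection{Deduction of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main} from the statements above]
(1) By Proposition~\ref{p:fib}, $\Hom_\bullet(M,M')=\lim_n\Hom_\bullet(M_n,M')$ is the limit of a tower of fibrations of Kan complexes. It is therefore a Kan complex, and it is equivalent to $\Map(M,M')$ by Proposition~\ref{p:naive}. The subset $\Iso_\bullet(M,M')$ is either empty or isomorphic to a simplicial group, so it is a Kan complex too. By Theorem~\ref{t:compress}, its inclusion into the union of the components consisting of equivalences is a weak equivalence.

(2) Uniqueness follows from (1).

We check that a parametrized affine variety $X$ is $\A^1$-connected. By Proposition~\ref{p:local}, every morphism from a smooth scheme to $X$ is Zariski-locally homotopic to a rational point. Moreover, $X$ is covered by open subsets whose inclusions are inessential. All rational points of such a subset are homotopic. Any two nonempty open subsets share a rational point, since $X$ is unirational. So $X$ is $\A^1$-connected, and hence so is every Oka ind-variety.

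For the converse we first prove the following.

\smallskip\noindent
$(*)$ \emph{Let $\cX=\colim K_n$ with $K_n$ compact. Suppose that each $K_n\to\cX$ factors in $H(k)$ through a parametrized affine variety $Y_n$. Then $\cX$ is equivalent to an Oka ind-variety.}
\smallskip

By compactness, $Y_n\to\cX$ factors through some $K_{n'}$. For large $n'$ the composite $K_n\to Y_n\to K_{n'}$ agrees with the transition map in the homotopy category. After passing to a subsequence, $\cX$ is thus the colimit of a sequence $Y_1\to Y_2\to\cdots$ in $H(k)$. Proposition~\ref{p:naive}, applied to $Y_{n+1}\times\A^\infty$, shows that its arrows come from morphisms of schemes $u_n$.

Put $M_1=Y_1$. Given $M_n$, a product of $Y_n$ with an affine space, choose a closed immersion $e_n\colon M_n\to\A^{r}$. Embed $M_n$ into $M_{n+1}=Y_{n+1}\times\A^r\times\A^1$ by $(u_n\circ pr,e_n,0)$. Then $\colim M_n$ is an Oka ind-variety equivalent to $\cX$, which proves $(*)$.

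Now let $\cX=\colim K_n$ be $\A^1$-connected, with $K_n$ smooth. We may take the $K_n$ affine and nonempty. The space $\cX$ has a rational point, and its stalks at the generic points of $K_n$ are connected. Hence $K_n\to\cX$ is null on a dense principal open subset $(K_n)_f$, and so it factors through $K_n/(K_n)_f$. Proposition~\ref{p:model} shows that $(*)$ applies.

(3) Pulling the pair back to a vector bundle torsor, we may assume that $X$ is affine. Write $X-U=V(f_1,\dots,f_r)$, and put $Y=X\times\A^r$ and $f=\sum f_iy_i$. Then $f$ is a nonzerodivisor, and $\widetilde U=\{f=1\}$ is a vector bundle torsor over $U$. The maps of pairs
\[(Y,\widetilde U)\longrightarrow(Y,Y_f)\longrightarrow(X,U)\]
show that $X/U$ is a retract of $Y/Y_f$ in $H(k)$. So $(*)$ applies to the constant sequence $K_n=X/U$. Finally, $\OS(X/U)$ is $\A^1$-connected and ind-smooth by Theorem~\ref{t:Ts} and Proposition~\ref{p:Fr}.
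\end{proof}

\begin{proof}[Proof of the corollaries]
For Corollary~\ref{c:bundle}, choose vector bundle torsors $\widetilde X\to X$ and $\widetilde Y\to Y$ with affine total spaces, taking the identity maps in the affine case. By Example~\ref{ex}, $\widetilde X\times\A^\infty$ and $\widetilde Y\times\A^\infty$ are Oka ind-varieties. If $X\simeq Y$, they are isomorphic. Conversely, the projection of an $\A^\infty$-bundle is a motivic equivalence.

For Corollary~\ref{c:sphere}, let $Q_n=\{x_1y_1+\dots+x_ny_n=1\}$. It is a vector bundle torsor over $\A^n-0$, so it is parametrized for $n\geq2$. The subscheme $\{x_{n+1}=0\}$ of $Q_{n+1}$ is $Q_n\times\A^1$. Thus $\colim Q_n$ is an Oka ind-variety. It is contractible, because the inclusions $\A^n-0\to\A^{n+1}-0$ are null-homotopic. A retract of $\A^n$ is also parametrized and contractible. Conversely, if $X\times\A^\infty\cong\A^\infty$, then $X\times0$ lies in some $\A^n$, and the projection to $X$ is a retraction. The last assertion is Theorem~\ref{main}(1) for $M=M'=\A^\infty$.

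For Corollary~\ref{c:stable}, note that $T^{\wedge n}\wedge X_+$ is the quotient of $\A^n\times X$ by a dense open subset. Two compact pointed spaces are stably equivalent exactly when they become equivalent after finitely many $T$-suspensions~\cite[Theorem 5.2]{VoICM}. An equivalence between $\A^1$-connected pointed spaces can be made pointed.
\end{proof}

It remains to prove the statements of Groups 2--4.

\section{Lifting polynomial paths to an affine space}

In this section $X$ is an affine variety. We fix a closed immersion of $X$ into an affine space, and treat points of $X$ as vectors. The letter $v$ stands for a tuple of variables.

\begin{lemma}\label{l:clear}
Let $a$ be a nonzerodivisor in a $k$-algebra $A$. Let $Q\in X(A_a[v])$ satisfy $Q(0)\in X(A)$. Then for all large $m$ the point $Q(a^mv)$ lies in $X(A[v])$ and is congruent to $Q(0)$ modulo $a$.
\end{lemma}

\begin{proof}
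The substitution multiplies each of the finitely many nonconstant coefficients by a positive power of $a^m$.
\end{proof}

\begin{lemma}\label{l:approx}
Let $A\to B$ be a map of $k$-algebras. Let $g\in A$ be a nonzerodivisor in both, with $A/g^m\cong B/g^m$ for all $m$. Let $P\colon\A^N\to X$ and $\xi\in B_g^N$ satisfy $P(\xi)\in X(B)$. Then there are $m$ and $\xi'\in A_g^N$ such that
\[\xi'-\xi\in g^mB^N\qquad\text{and}\qquad P(\xi'+g^mv)\in X(A[v]).\]
\end{lemma}

\begin{proof}
The hypothesis gives $A=B\cap A_g$ and $B_g=A_g+g^mB$. Choose $m$ with $P(\xi+g^mv)\in X(B[v])$, by Lemma~\ref{l:clear}. Then choose $\xi'\in A_g^N$ in $\xi+g^mB^N$. The coefficients of $P(\xi'+g^mv)$ lie both in $B$ and in $A_g$.
\end{proof}

\begin{lemma}\label{l:poly}
Let $R$ be a local ring of an affine space $\Spec k[u]$. Let $g\in R[y]=R[y_1,\dots,y_e]$ be nonzero modulo the maximal ideal of $R$. Let $P\colon\A^N\to X$ and $\xi'\in R[y]_g^N$ be such that $Q(y,v)=P(\xi'+g^mv)$ lies in $X(R[y,v])$. Then $Q$ is inessential.
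\end{lemma}

\begin{proof}
Since $k$ is infinite, $g(y^0)$ is a unit for some $y^0\in k^e$. Introduce variables $w=(w_1,\dots,w_N)$, and put
\[v^0(w)=g(y^0)^{-m}\bigl(w-\xi'(y^0)\bigr).\]
The point $Q(y^0+y',v^0(w)+v')$ is defined over $k[u,w]_\psi[y',v']$, for some $\psi\in k[u]$ which is invertible in $R$. Its value at $y'=v'=0$ is $P(w)$. By Lemma~\ref{l:clear}, for large $l$ the formula
\[P'(u,w,y',v')=Q\bigl(y^0+\psi^ly',\,v^0(w)+\psi^lv'\bigr)\]
defines a morphism from an affine space to $X$. We have
\[Q(y,v)=P'\bigl(u,\,0,\,\psi^{-l}(y-y^0),\,\psi^{-l}(v-v^0(0))\bigr).\qedhere\]
\end{proof}

\begin{lemma}\label{l:generic}
Let $B$ be a variety with function field $K$, and let $b\in B$. If $\gamma\in X(\cO_{B,b}[t])$ is inessential over $K[t]$, then it is inessential.
\end{lemma}

\begin{proof}
We may assume that $B$ is affine and that $\gamma$ is defined on $B\times\A^1$. Write $\gamma=P(\xi)$ with $\xi\in\cO(B)_h[t]^N$ and $h\neq0$. There is nothing to prove unless $b\in V(h)$. In that case take $R[y]\to\cO$ and $g$ from Lemma~\ref{l:Gabber}, and apply Lemma~\ref{l:approx} to $R[y,t]\to\cO[t]$. We get a point $Q=P(\xi'+g^mv)$ of $X(R[y,t,v])$, which is inessential by Lemma~\ref{l:poly}. The substitution $v=(\xi-\xi')/g^m\in\cO[t]^N$ sends $Q$ to $\gamma$.
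\end{proof}

In the next lemma the polynomial $G$ is allowed to have larger degree than $H$.

\begin{lemma}\label{l:divisor}
Let $R$ be a discrete valuation ring containing $k$, with uniformizer $\varpi$ and residue field $K$. Let $H\in K[t]$ be monic of positive degree, let $C$ be a smooth affine scheme, and let $c\in C(K[t]/H)$. Then $H$ has a lift $G\in R[t]$ such that $c$ lifts to $C(R[t]/G)$.
\end{lemma}

\begin{proof}
Let $L$ be the fraction field of $R$. Choose a monic lift $\widetilde H$ of $H$ with nonzero discriminant. Since $C$ is smooth, $c$ lifts to the henselization of $R[t]/\widetilde H$ along $\varpi$. Hence it lifts to an \'etale $R[t]/\widetilde H$-algebra $A$ with $A/\varpi=K[t]/H$. The algebra $A$ is flat and of finite type over $R$, and $A_L=A[1/\varpi]$ is a product of finite separable extensions $L_i$ of $L$. We look for $t'\in t+\varpi A$ with $A=R[t']$.

The valuation of $R$ has finitely many extensions $w$ to the fields $L_i$. Call $w$ bad if it is negative on some element of $A$. Since $k$ is infinite, there is one $\alpha\in A$ on which all bad $w$ are negative. They are then negative on $t+\varpi\alpha^l$ for large $l$.

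Let $\Lambda\subset A$ be the $R$-span of an $L$-basis of $A_L$ consisting of elements integral over $R$. The set $t+\varpi\alpha^l+\varpi\Lambda$ is Zariski dense in the $L$-vector space $A_L$. So it contains an element $t'$ with $L[t']=A_L$. All bad $w$ are negative on $t'$. Therefore every valuation ring of $L_i$ containing the image of $R[t']$ contains the image of $A$. It follows that $A$ is integral, and hence finite, over $R[t']$. The finite module $A/R[t']$ vanishes modulo $\varpi$ and after inverting $\varpi$, so it is zero.

By flatness and Gauss's lemma, the kernel of the surjection $R[t]\to A$, $t\mapsto t'$, is generated by one polynomial $G$. Modulo $\varpi$ this surjection is the quotient map $K[t]\to K[t]/H$. After multiplying by a unit of $R$, the polynomial $G$ thus reduces to $H$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:local}]
The generic point of $X$ is inessential by hypothesis. By Lemma~\ref{l:generic}, $X$ is covered by open subsets with inessential inclusions. So every point of $X$ with values in a field is inessential. By Lemma~\ref{l:generic} again, it suffices to treat a point $\gamma\in X(K[t])$, where $K$ is a finitely generated extension of $k$.

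As $\gamma$ is inessential over $K(t)$, we have $\gamma=P(\xi)$ with $\xi\in K[t]_H^N$. Here $H$ may be taken monic, squarefree and of positive degree. We now use twice that $k$ is perfect.
\begin{itemize}
\item The field $K$ is the function field of a hypersurface. So it is the residue field of a discrete valuation ring $R$ which is a local ring of an affine space.
\item There is a smooth $k$-algebra $D$ with fraction field $K$, over which $\gamma$, $H$ and $\xi$ are defined, such that $C=\Spec D[t]/H$ is smooth.
\end{itemize}
Lemma~\ref{l:divisor} gives a lift $G\in R[t]$ of $H$, and a lift $\theta_1\colon D[t]/H\to R[t]/G$ of the natural map to $K[t]/H$.

The morphism $H\colon\Spec D[t]\to\A^1$ is smooth along $C$. For each $j\geq1$ the map
\[R[t]/G^{j+1}\longrightarrow R[t]/G^{j}\times_{K[t]/H^{j}}K[t]/H^{j+1}\]
is surjective with square-zero kernel. Lifting $\theta_1$ step by step, we get a $k$-algebra map $\theta$ from $D[t]$ to the $G$-adic completion $B$ of $R[t]$. It satisfies $\theta(H)=G$, and modulo $\varpi$ it is the natural map to the $H$-adic completion of $K[t]$.

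Apply Lemma~\ref{l:approx} to $R[t]\to B$, $g=G$ and $\theta(\xi)$. We obtain $\xi'\in R[t]_G^N$ with $\xi'-\theta(\xi)\in G^mB^N$, such that $Q=P(\xi'+G^mv)$ lies in $X(R[t,v])$. The point $Q$ is inessential by Lemma~\ref{l:poly}. The reduction $\bar\xi'$ of $\xi'$ modulo $\varpi$ satisfies $\xi-\bar\xi'\in H^mK[t]^N$. So reduction modulo $\varpi$, followed by the substitution $v=(\xi-\bar\xi')/H^m$, sends $Q$ to $\gamma$.
\end{proof}

\section{Extension of homotopies}

In this section $X$ is a parametrized affine variety. A \emph{spray} is a morphism $s\colon X\times\A^N\to X$ with $s(x,0)=x$. If $s$ and $s'$ are sprays, then so is $(x,v,v')\mapsto s'(s(x,v),v')$.

\begin{lemma}\label{l:spray}
Let $\Lambda$ be a Noetherian $k$-algebra, and let $I$ be an ideal in its Jacobson radical. Let $x,x'\in X(\Lambda)$ be congruent modulo $I$. Then $x'=s(x,\eta)$ for some spray $s$ and some vector $\eta$ with entries in $I$.
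\end{lemma}

\begin{proof}
Fix $x'$. Call an ideal $J$ \emph{good} if there is a spray $s$ for which the conclusion holds for all $x$ congruent to $x'$ modulo $IJ$. The zero ideal is good, and we must show that $\Lambda$ is good.

By Proposition~\ref{p:local}, $X$ is covered by finitely many principal open subsets $X_\phi$, each with a morphism $\pi\colon\A^N\to X$ and a section $\sigma$ of $\pi$ over $X_\phi$. The elements $b=\phi(x')$ generate the unit ideal. So it is enough to prove that if $J$ is good, then $J+(b^m)$ is good for large $m$.

Write $\sigma=\sigma_0/\phi^c$ with $\sigma_0$ regular on $X$. By Lemma~\ref{l:clear},
\[s_1(y,v)=\pi\bigl(\sigma(y)+\phi(y)^lv\bigr)\]
is a spray for some $l$. Work in the ring $\bar\Lambda=\Lambda/IJ$. Choose $\nu\geq1$ such that $b^\nu$ kills all $b$-power torsion of $\bar\Lambda$. Then $b^\nu\bar\Lambda$ has no nonzero $b$-power torsion. Put $m=\nu+c+l+1$.

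Suppose that $x\equiv x'$ modulo $Ib^m\bar\Lambda$. Then $\phi(x)=b\varepsilon$ for a unit $\varepsilon\in1+Ib^{m-1}\bar\Lambda$. Over $\bar\Lambda_b$ we have
\[\sigma(x')-\sigma(x)=b^{-c}\bigl(\sigma_0(x')-\varepsilon^{-c}\sigma_0(x)\bigr)=\phi(x)^l\eta\]
for a vector $\eta$ with entries in $Ib^\nu\bar\Lambda$. The points $s_1(x,\eta)$ and $x'$ agree modulo $b^\nu$ and after inverting $b$. So they agree over $\bar\Lambda$. Lift $\eta$ to a vector with entries in $I$. Then $s_1(x,\eta)\equiv x'$ modulo $IJ$, and it remains to compose $s_1$ with the spray which serves for $J$.
\end{proof}

\begin{lemma}\label{l:transport}
For each $P\colon\A^N\to X$ there is a morphism $\Theta\colon X\times\A^N\times\A^N\to X$ such that
\[\Theta(x,\xi,\xi)=x\qquad\text{and}\qquad\Theta(P(\xi),\xi,\xi')=P(\xi').\]
\end{lemma}

\begin{proof}
Let $I\subset\cO(X\times\A^N)$ be the ideal of the graph $\{x=P(\xi)\}$. Apply Lemma~\ref{l:spray} to the localization at $1+I$. We find $\psi\in1+I$, a spray $s$, and a vector $\eta$ with entries in $I_\psi$, such that $x=s(P(\xi),\eta)$. By Lemma~\ref{l:clear}, the expression
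\[\Theta(x,\xi,\xi+v)=s\bigl(P(\xi+\psi^mv),\eta(x,\xi)\bigr)\]
is regular for large $m$. It equals $x$ for $v=0$. On the graph we have $\psi=1$ and $\eta=0$, which gives the second identity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:HEP}]
We may assume that $U$ is irreducible. Let $\gamma\colon Z\times\A^1\to X$ be the given homotopy. By Proposition~\ref{p:local}, there are nonzero $a_1,\dots,a_r\in\cO(U)$ with no common zero on $Z$, such that $\gamma=P_j(\xi_j)$ on $Z_{a_j}\times\A^1$. Extend the vector of functions $\xi_j$ to $U_{a_j}\times\A^1$. Let $\Theta_j$ be attached to $P_j$ by Lemma~\ref{l:transport}.

By Lemma~\ref{l:clear}, for large $m$ the formulas
\[\Psi_j(x,u,t,s)=\Theta_j\bigl(x,\,\xi_j(u,t),\,\xi_j(u,t+a_j^ms)\bigr)\]
define morphisms $X\times U\times\A^2\to X$. They equal $x$ where $s=0$ and where $a_j=0$. Checking separately where $a_j$ is zero and where it is not, we see that on $Z\times\A^2$
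\[\Psi_j(\gamma(z,t),z,t,s)=\gamma(z,t+a_j^ms).\]

Choose $c_j\in\cO(U)$ with $\sum c_ja_j^m=1$ on $Z$, and put $\lambda_j=\sum_{i\leq j}c_ia_i^m$. Define
\[f_0(u,t)=f(u),\qquad f_j(u,t)=\Psi_j\bigl(f_{j-1}(u,t),\,u,\,t\lambda_{j-1},\,tc_j\bigr).\]
By induction, $f_j(u,0)=f(u)$, and $f_j(z,t)=\gamma(z,t\lambda_j)$ on $Z\times\A^1$. So $f_r$ is the required homotopy.
\end{proof}

\section{Unknotting and Nisnevich excision}

Let $M$ be an Oka ind-variety. Proposition~\ref{p:HEP} holds for morphisms to $M$, since the data land in some $M_n$.

\begin{lemma}\label{l:embed}
Let $U$ and $B$ be affine schemes of finite type, and let $A\subset U$ be a closed subscheme. Suppose that $(g,b)\colon U\to M\times B$ restricts to a closed immersion on $A$. Then there is a homotopy $g_t$, constant on $A$, such that $g_0=g$ and $(g_1,b)$ is a closed immersion.
\end{lemma}

\begin{proof}
Let $g$ land in $M_n$. The ring $\cO(U)$ is the sum of the image of $\cO(M_n\times B)$ and the ideal of $A$. So it is generated over that image by finitely many functions $e=(e_1,\dots,e_r)$ vanishing on $A$. Iterating condition (2) of Definition~\ref{d:oka}, extend the inclusion of $M_n$ to a closed immersion $\iota\colon M_n\times\A^r\to M$. Put $g_t=\iota(g,te)$.
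\end{proof}

The next lemma plays the role of the uniqueness of embeddings into a large affine space, for which see~\cite{Kal,Sri}.

\begin{lemma}\label{l:unknot}
Let $Z\to B$ be a morphism of smooth affine schemes. Let $i_0,i_1\colon Z\to M\times B$ be closed immersions over $B$ whose projections to $M$ are homotopic. Then $i_1=\Phi\circ i_0$ for some automorphism $\Phi$ of $M\times B$ over $B$.
\end{lemma}

\begin{proof}
Choose any $n$ with $i_0(Z)\subset M_n\times B$. Put $Z'=M_n\times B$, and let $i_0'$ be its inclusion. View $Z$ inside $Z'$ through $i_0$. By Proposition~\ref{p:HEP}, $pr_M\circ i_1$ extends to a morphism $Z'\to M$ homotopic to $pr_M\circ i_0'$. By Lemma~\ref{l:embed}, the extension can be chosen so that it defines a closed immersion $i_1'\colon Z'\to M\times B$ over $B$. The triple $(Z',i_0',i_1')$ extends $(Z,i_0,i_1)$ and satisfies the same hypotheses.

Repeat this step, exchanging the roles of the two immersions each time and letting $n$ tend to infinity. We get an ind-scheme $N=\colim(Z\subset Z'\subset Z''\subset\cdots)$ and two morphisms $\tilde\imath_0,\tilde\imath_1\colon N\to M\times B$. Each is injective, and its image contains every $M_n\times B$. So both are isomorphisms, and we take $\Phi=\tilde\imath_1\circ\tilde\imath_0^{-1}$.
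\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:fib}]
Let $G_n$ be the group of automorphisms of $M\times U\times\Delta^n$ over $U\times\Delta^n$. The simplicial group $G$ acts compatibly on $\Hom_\bullet(U,M)$ and $\Hom_\bullet(Z,M)$. Fix $f\colon U\to M$. Let $O_U$ and $O_Z$ be the connected components of $f$ and of $f|_Z$.

An $n$-simplex of $O_U$ is homotopic to $f\circ pr_U$ as a morphism $U\times\Delta^n\to M$. Apply Lemma~\ref{l:unknot} to the two graphs, over the base $B=U\times\Delta^n$. It shows that the simplex lies in the orbit $G\cdot f$. An $n$-simplex of $O_Z$ is homotopic to $f|_Z\circ pr_Z$. By Proposition~\ref{p:HEP}, it extends to a morphism $U\times\Delta^n\to M$ homotopic to $f\circ pr_U$. Thus $O_U\subset G\cdot f$ and $O_Z\subset G\cdot f|_Z$.

The orbit maps $G\to G\cdot f$ and $G\to G\cdot f|_Z$ are quotients by simplicial subgroups, so they are Kan fibrations. Consider a horn in $O_U$ together with a filler of its image in $O_Z$. The horn lifts to $G$, because the inclusion of a vertex into a horn is anodyne. Fill the lift in $G$ over the given filler, and map the result to $G\cdot f$.
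\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:naive}]
For any $k$-algebra $A$ put $S(A)=M(A\otimes\cO(\Delta^\bullet))$. This functor preserves finite limits and filtered colimits. We verify the hypothesis of Theorem~\ref{t:AHW}. It is trivial on the components of $\Spec A$ where $g=0$, so let $g$ be a nonzerodivisor. By flatness, $A/g^m\cong B/g^m$ for all $m$.

Choose a surjection $A[z]=A[z_1,\dots,z_N]\to B$, and let $\zeta\in B^N$ be the image of $z$. The map $S(A_g)\to S(A_g[z])$ is a weak equivalence, and $S(A_g[z])\to S(B_g)$ is a Kan fibration by Proposition~\ref{p:fib}. Therefore the homotopy pullback in question is $S(C)$, where
\[C=A_g[z]\times_{B_g}B=\{p\in A_g[z]\ :\ p(\zeta)\in B\}.\]

Choose $\zeta_m\in A^N$ congruent to $\zeta$ modulo $g^m$, and put $C_m=A[(z-\zeta_m)/g^m]$. These are polynomial rings over $A$, and $C_m\subset C_{m+1}\subset C$. We claim that they exhaust $C$. If $p\in C$, then $p(\zeta+g^mv)\in B[v]$ for large $m$. Hence
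\[p(\zeta_m+g^mv)\in B[v]\cap A_g[v]=A[v],\]
which means that $p\in C_m$. Each map $S(A)\to S(C_m)$ is a weak equivalence, and so $S(A)\to S(C)$ is one too.
\end{proof}

\section{Deforming equivalences to isomorphisms}

In this section we prove Theorem~\ref{t:compress}. For a smooth affine scheme $Z$ put
\[S(Z)=\Hom_\bullet(Z,M)\times\Delta[n],\qquad S'(Z)=\Hom_\bullet(Z,M').\]
Composition with $F$ is a map $S(Z)\to S'(Z)$. It is a weak equivalence by Proposition~\ref{p:naive}. Let
\[\cP(Z)=S(Z)\times_{S'(Z)}S'(Z)^{\Delta[1]}\]
be its mapping path space. The projection $\cP(Z)\to S(Z)$ and the endpoint map $\cP(Z)\to S'(Z)$ are weak equivalences.

\begin{lemma}\label{l:paths}
Let $Z\subset U$ be a closed immersion of smooth affine schemes. Then
\[q\colon\cP(U)\longrightarrow\cP(Z)\times_{S(Z)\times S'(Z)}\bigl(S(U)\times S'(U)\bigr)\]
is a Kan fibration. The two maps
\[\cP(U)\to\cP(Z)\times_{S(Z)}S(U),\qquad\cP(U)\to\cP(Z)\times_{S'(Z)}S'(U)\]
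are trivial Kan fibrations.
\end{lemma}

\begin{proof}
By Proposition~\ref{p:fib}, $S(U)\to S(Z)$ and $S'(U)\to S'(Z)$ are fibrations. The map $q$ is a base change of the fibration
\[S'(U)^{\Delta[1]}\longrightarrow S'(Z)^{\Delta[1]}\times_{S'(Z)^{\partial\Delta[1]}}S'(U)^{\partial\Delta[1]}.\]
Each of the other two maps is $q$ followed by a base change of a restriction map, so it is a fibration. It is a weak equivalence by right properness and the two-out-of-three property.
\end{proof}

\begin{definition}
A \emph{partial isomorphism} consists of a smooth affine scheme $Z$ and an $n$-simplex $w$ of $\cP(Z)$ lying over the nondegenerate $n$-simplex of $\Delta[n]$. It is subject to two conditions.
\begin{itemize}
\item The morphisms $i\colon Z\times\Delta^n\to M\times\Delta^n$ and $i'\colon Z\times\Delta^n\to M'\times\Delta^n$ determined by $w$ are closed immersions.
\item The simplicial homotopy from $F\circ i$ to $i'$ determined by $w$ is constant on $\partial\Delta[n]$.
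\end{itemize}
\end{definition}

\begin{lemma}\label{l:forth}
For each $l$, every partial isomorphism extends along some closed immersion $Z\subset U$ to one for which the image of $i$ contains $M_l\times\Delta^n$. The same is true with $i'$ and $M'_l$ in place of $i$ and $M_l$.
\end{lemma}

\begin{proof}
We prove the second assertion. Let $i'_0\colon Z\to M'$ be the fibre of $i'$ over a vertex of $\Delta^n$. Lemma~\ref{l:unknot} gives an automorphism $\Phi$ of $M'\times\Delta^n$ over $\Delta^n$ with $i'=\Phi\circ(i_0'\times\mathrm{id})$. Take $U=M'_m$, with $m$ so large that $U$ contains $i_0'(Z)$ and $U\times\Delta^n$ contains $\Phi^{-1}(M'_l\times\Delta^n)$. The restriction $j'$ of $\Phi$ to $U\times\Delta^n$ is a closed immersion. It extends $i'$, and its image contains $M'_l\times\Delta^n$.

Over the proper faces of $\Delta^n$ the morphism $F$ is invertible. There $F^{-1}\circ j'$ and the constant homotopy define a map $\partial\Delta[n]\to\cP(U)$, which restricts on $Z$ to the boundary of $w$. By the last trivial fibration of Lemma~\ref{l:paths}, this map extends to an $n$-simplex $\tilde w$ of $\cP(U)$ lying over $(w,j')$. Let $j\colon U\times\Delta^n\to M\times\Delta^n$ be its other component. It remains to make $j$ a closed immersion.

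Let $A\subset U\times\Delta^n$ be the reduced union of $Z\times\Delta^n$ and $U\times\partial\Delta^n$. Its ideal is $t_0\cdots t_n\cdot I_Z$. The morphism $j$ is a closed immersion on $Z\times\Delta^n$ and on the product of $U$ with each proper face. So $j|_A$ is finite. The fibre of $A$ over a point of $\Delta^n$ is a base change of $U$ if the point is on the boundary, and of $Z$ otherwise. Thus $j|_A$ is a closed immersion on each fibre, and by Nakayama's lemma it is a closed immersion.

By Lemma~\ref{l:embed}, a homotopy constant on $A$ deforms $j$ to a closed immersion. It induces a simplicial homotopy in $S(U)$ which is constant on $\partial\Delta[n]$ and has constant image in $S(Z)$. Keeping $w$ and $j'$ fixed, lift this homotopy along $q$, relative to $\partial\Delta[n]$ and starting at $\tilde w$. Its end is the required partial isomorphism.

For the first assertion, enlarge $i$ to $j$ in the same way. Use $F\circ j$ on the boundary, apply the other trivial fibration of Lemma~\ref{l:paths}, and then deform $j'$.
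\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:compress}]
Start from $Z=\emptyset$, and apply the two assertions of Lemma~\ref{l:forth} alternately with $l=1,2,\dots$. Let $N$ be the colimit of the resulting schemes. We obtain isomorphisms
\[i\colon N\times\Delta^n\to M\times\Delta^n,\qquad i'\colon N\times\Delta^n\to M'\times\Delta^n\]
over $\Delta^n$. We also obtain a simplicial homotopy from $F\circ i$ to $i'$ in $\Hom_\bullet(N,M')$, relative to the boundary. Composing it with $i^{-1}$ gives a simplicial homotopy from $F$ to the isomorphism $i'\circ i^{-1}$, again relative to the boundary.
\end{proof}

\section{A smooth affine model of $Y/Y_f$}

The construction below is a variant of the one by which Asok, Doran and Fasel~\cite{ADF} identify even-dimensional quadrics with motivic spheres. For an ideal $J$ and a nonzerodivisor $a$ in a ring $A$, write $A[J/a]$ for the subalgebra of $A_a$ generated by $J/a$. It depends only on $a$ and $J+(a)$, and it commutes with flat base change.

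\begin{proof}[Proof of Proposition~\ref{p:model}]
Embed $Y$ into $\A^N=\Spec k[u]$, and extend $f$ to a polynomial $F$. Let $J\subset k[u,z]$ be the ideal of $(\A^N\times0)\sqcup(Y\times1)$. Put
\[Y'=\Spec k[u,z][J/F^2],\qquad Z'=\{F=0,\ z=1\}\subset Y'.\]
The scheme $Y'$ is integral, affine and of finite type.

Outside $\{F=0,\ z=1\}$ the ideals $J+(F^2)$ and $(z,F^2)$ coincide. On $\Spec k[u,z/F^2]$ the equation $F=0$ forces $z=0$. Therefore
\begin{equation}\label{e:cell}
Y'-Z'=\Spec k[u,z/F^2]\cong\A^{N+1}.
\end{equation}

We next describe $Y'$ near $Z'$. Let $\cN\to Y$ be the normal bundle of $Y\times1$ in $\A^{N+1}$. Since $Y$ is smooth and affine, $Y\times1$ has an affine \'etale neighbourhood $\Spec E$ in $\{z\neq0\}$ with an \'etale map to $\cN$. We choose it so that this map identifies $Y\times1$ with the zero section, and so that $Y$ is the whole preimage both of $Y\times1$ and of the zero section. Let $I\subset E$ be the ideal of $Y$. Denote by $f$ also the pullbacks of $f$ to $\cN$ and to $E$. Then $F-f\in I$.

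In $E[I/F^2]$ we have $f=F\varepsilon$ with $\varepsilon\equiv1$ modulo $F$. In $E[I/f^2]$ we have $F=f\varepsilon'$ with $\varepsilon'\equiv1$ modulo $f$. It follows that
\[E[I/F^2][1/\varepsilon]=E[I/f^2][1/\varepsilon']\]
as subrings of $E_{fF}$. Let $Y''$ be the spectrum of this ring.

The left-hand description gives an \'etale map $Y''\to Y'$. It is an isomorphism over $Z'$, and the preimage of $Z'$ is $\{F=0\}=\{f=0\}$. Now let $\cN'$ be obtained from $\cN$ by dividing the ideal of the zero section by $f^2$. Then $\cN'$ is again a vector bundle over $Y$. The right-hand description gives an \'etale map $Y''\to\cN'$, which is an isomorphism over $\{f=0\}$.

Thus $Y'$ is smooth along $Z'$. By~\eqref{e:cell} it is a parametrized affine variety. Finally, \eqref{e:cell} and Nisnevich excision give
\[Y'\simeq Y'/(Y'-Z')\cong Y''/Y''_f\cong\cN'/\cN'_f\simeq Y/Y_f.\qedhere\]
\end{proof}

\section{Ind-smoothness of the spaces $Fr(-,(X,U))$}

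Let $X$ be a smooth affine scheme and $S=X-U$. We recall the definition from~\cite{GP,Ts}. An element of $Fr_m(B,(X,U))$ consists of two pieces of data. The first is a closed subset $Z\subset\A^m_B$ which is finite over $B$. The second is the germ of a morphism $\phi$ from an \'etale neighbourhood of $Z$ to $\A^m\times X$, with $\phi^{-1}(0\times S)=Z$ as sets. For affine $B$ the germ is the same thing as a morphism defined on the henselization of $\A^m_B$ along $Z$, see~\cite[Appendix A]{EHKSY}. We write $Fr(B)$ for the colimit over $m$.

The next lemma combines closed gluing with lifting to \'etale neighbourhoods, in the spirit of~\cite[Section 2]{EHKSY}. It holds over any field.

\begin{lemma}\label{l:Fr}
Let $A\subset B$ be a closed immersion and $\alpha\colon A\to Y$ a finite morphism of affine schemes of finite type. Let $c_B\in Fr(B)$ and $c_Y\in Fr(Y)$ agree on $A$. Then there are a smooth affine scheme $Y'$, a closed immersion $Y\to Y'$ and a finite morphism $B\to Y'$, which agree on $A$, and an element of $Fr(Y')$ which restricts to $c_Y$ and $c_B$.
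\end{lemma}

\begin{proof}
Choose a level $m$ at which $c_B$ and $c_Y$ are defined and agree. Let $P$ be the spectrum of $\cO(Y)\times_{\cO(A)}\cO(B)$. It is of finite type, $Y\to P$ is a closed immersion, and $Y\sqcup B\to P$ is finite and surjective.

Let $Z\subset\A^m_P$ be the union of the images of the two supports. It is finite over $P$, and its preimages are the given supports. Henselization is flat and commutes with finite base change. So the henselization along $Z$ over $P$ is the fibre product of the henselized rings over $Y$ and $B$, taken over the one for $A$. The two morphisms to the affine scheme $\A^m\times X$ therefore glue. This gives $(Z,\phi)\in Fr_m(P,(X,U))$.

Embed $P$ into $\A^N$. Let $R$ be the henselization of $\cO(\A^N)$ along $P$, and let $I\subset R$ be the ideal of $P$. Since $\A^m\times X$ is smooth and affine, $\phi$ lifts to the henselization of $\A^m_R$ along $Z$. So it lifts to a morphism $\tilde\phi$ on an affine \'etale neighbourhood $W$ of $Z$ in $\A^m_R$. Put $\widetilde Z=\tilde\phi^{-1}(0\times S)$. After refining $W$, the scheme $\widetilde Z$ is quasifinite over $R$ and meets $V(I)$ exactly in $Z$.

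By Zariski's main theorem and the lifting of idempotents, $\widetilde Z=Z'\sqcup Z''$, where $Z'$ is finite over $R$ and contains $Z$. Remove $Z''$ from $W$. The map $Z'\to\A^m_R$ is a closed immersion modulo $I$, because $W\to\A^m_R$ is an isomorphism on infinitesimal neighbourhoods of $Z$. By Nakayama's lemma it is a closed immersion. So $(Z',\tilde\phi)$ is a framed correspondence over $R$ which extends $(Z,\phi)$. It descends to an affine \'etale neighbourhood $Y'$ of $P$ in $\A^N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:Fr}]
The pair is defined over a countable subfield $k_0$, and we first work over $k_0$. We construct closed immersions $Y_1\subset Y_2\subset\cdots$ of smooth affine schemes, with compatible elements $c_j\in Fr(Y_j)$, such that $N=\colim Y_j$ has the following property.

\smallskip\noindent
$(**)$ \emph{Let $A\subset B$ be a closed immersion of affine schemes of finite type. Let $\alpha\colon A\to N$ be finite, and let $c\in Fr(B)$ extend the induced element of $Fr(A)$. Then $\alpha$ extends to a finite morphism $B\to N$ which induces $c$.}
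\smallskip

For each $Y_j$ there are only countably many such problems, up to isomorphism. Enumerate them diagonally, and solve one at each step by Lemma~\ref{l:Fr}. This gives $N$.

Let $V$ be an affine scheme of finite type. We claim that
\[\Hom_\bullet(V,N)\longrightarrow Fr(V\times\Delta^\bullet)\]
is a weak equivalence. Let $K\subset L$ be finite ordered simplicial complexes, with compatible maps from $K$ to the source and from $L$ to the target. By simplicial approximation, it suffices to lift the map on $L$, after changing the map on $K$ by a homotopy over the target.

The map on $K$ lands in some $\Hom_\bullet(V,Y_j)$. Let $|K|$ be the union of the affine spans of the simplices of $K$, inside the affine space with basis the vertices. Choose a closed immersion $e\colon V\times|K|\to\A^r$. By $(**)$, the inclusion of $Y_j$ extends to a finite morphism $Y_j\times\A^r\to N$ which induces the pullback of $c_j$. Move the $\A^r$-coordinate linearly from $0$ to $e$. This is a homotopy over the target. At its end, every nondegenerate simplex of $K$ is given by a finite morphism $V\times\Delta^d\to N$.

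Now extend the lift over the remaining simplices of $L$, in order of dimension, using $(**)$ for $V\times\partial\Delta^d\subset V\times\Delta^d$. The hypothesis of $(**)$ holds for two reasons. First, the finite morphisms on the faces glue to a finite morphism on $V\times\partial\Delta^d$. Second, a framed correspondence on $V\times\partial\Delta^d$ is determined by its restrictions to the faces, since henselization is flat. The claim follows.

Both sides of the claim commute with filtered colimits of $k_0$-algebras. So it holds for all smooth affine $k$-schemes $V$. Hence $N\otimes_{k_0}k\to Fr(-,(X,U))$ is a motivic equivalence over $k$.
\end{proof}

\appendix

\section{Parametrized varieties}

We verify Example~\ref{ex}. The first assertion there is clear. For the others we use the shears of~\cite{Gr,Win}.

\begin{lemma}\label{l:shear}
Let $S\subset\A^N$ be closed of codimension at least $2$, and let $x$ be a rational point outside $S$. There is a morphism $\pi\colon\A^N\to\A^N-S$ with a section over a neighbourhood of $x$.
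\end{lemma}

\begin{proof}
A general line through $x$ misses the closure of $S$ in $\PP^N$. Choose coordinates with origin $x$ in which all the axes are such lines. The projection along the $i$th axis is then finite on $S$, and the image of $S$ misses the origin. So there is a polynomial $\phi_i$, independent of $x_i$, which vanishes on $S$ and satisfies $\phi_i(0)=1$.

The automorphism $\tau_i(t)$ which adds $t\phi_i$ to $x_i$ fixes $S$ pointwise. Put
\[\pi(t_1,\dots,t_N)=\tau_N(t_N)\cdots\tau_1(t_1)(0).\]
A section near the origin is given by $t_i=x_i/\phi_i(x_1,\dots,x_{i-1},0,\dots,0)$.
\end{proof}

Let $X$ be a proper retract rational variety. By definition there are dense open subsets $X'\subset X$ and $V\subset\A^N$, and morphisms $\sigma\colon X'\to V$ and $\rho\colon V\to X$, such that $\rho\sigma$ is the inclusion. Since $X$ is proper, $\rho$ extends to $\A^N-S$ for some $S$ of codimension at least $2$. Choose a rational point of $X'$, and apply Lemma~\ref{l:shear} to its image under $\sigma$. Then $\rho\pi\colon\A^N\to X$ has a section near the chosen point. So $X$ is parametrized.

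Finally, let $E\to X$ be a vector bundle torsor, and let $\pi\colon\A^N\to X$ have a section over a dense open subset. Then $\pi^*E\to E$ also has such a section. The torsor $\pi^*E$ is trivial, since $\A^N$ is affine, and the vector bundle is free by the Quillen--Suslin theorem. So $\pi^*E$ is an affine space, and $E$ is parametrized.

\end{document}
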